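# The Cauchy problem for the Einstein vacuum equations with cosmic strings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence, geometric uniqueness and continuous dependence for the Einstein vacuum equations in 3+1 dimensions with conical singularities along timelike surfaces, that is, for self-gravitating infinitely thin cosmic strings. Every cone angle in $(0,2\pi)$ is allowed. We assume no symmetry, analyticity or smallness, and prescribe no boundary data on the string. We also construct the spacetimes in which weak gravitational waves hit a string. For cone angles larger than $\pi$, an arbitrarily weak smooth wave makes the curvature unbounded, and the solution nevertheless continues.

## 1. Introduction

### Known results

A straight cosmic string of tension $(1-\beta)/4G$, $0<\beta<1$, is described by the flat cone [21]
$$g_0=-dt^2+dy^2+dr^2+r^2d\varphi^2,\qquad \varphi\in\mathbb R/2\pi\beta\mathbb Z .$$
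The basic dynamical question is whether Einstein's equations can evolve such a singularity. Three bodies of work bear on it.

* *Linear waves on a prescribed singular background.* For the scalar equation on string spacetimes see Vickers–Wilson [20] and Sanchez Sanchez–Vickers [17]. For propagation of singularities see Melrose–Vasy–Wunsch [14]. Hintz [9] gave a general solvability and regularity theory for linear tensorial equations with timelike curves of cone points.
* *Necessary conditions and special solutions.* Geroch–Traschen [8] showed that strings lie outside their class of metrics with distributional curvature. Vickers [19] and Unruh–Hayward–Israel–McManus [18] showed that the worldsheet of a thin string must be totally geodesic. Exact solutions with symmetry include Garfinkle's travelling waves [7].
* *Nonlinear existence in other settings.* There are theorems for smooth data [1,3], timelike boundaries [4,6], $L^2$ curvature [11], and curvature concentrated on null hypersurfaces [12]. None allows curvature concentrated in codimension two.

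To my knowledge there is no previous general existence or uniqueness theorem for the nonlinear problem. The exception is $1/\beta\in\mathbb N$, where one can take quotients of smooth spacetimes.

### Results

Put $\nu=1/\beta$ and let $y\in\mathbb R/\ell\mathbb Z$. Locally we use the Cartesian coordinates $x^0=t$, $x^1=y$, $x^2+ix^3=w=re^{i\varphi}$. They are rotated by $2\pi\beta$ on going around the string. Tensors are written in these coordinates, and derivatives act on components. Let
$$Z=(\partial_t,\partial_y,r\partial_r,\partial_\varphi),\qquad \mathcal A^s=\{u:\ |Z^\alpha u|\le C_\alpha r^s\text{ for all }\alpha\}.$$
A metric is **conic** if, near $S=\{r=0\}$ and for some $\delta>0$,
$$g=g_S+dr^2+r^2(d\varphi+\varpi)^2+\mathcal A^{1+\delta}.\tag{1.1}$$
Here $g_S$ is a smooth Lorentzian metric on $S$ with $dt$ timelike, and $\varpi$ is a smooth 1-form on $S$. Both are unknowns of the problem.

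Let $\Sigma$ be a 3-manifold and $\Gamma\subset\Sigma$ a finite union of disjoint circles, each with its own angle and tubular coordinates. Consider initial data $(g_\Sigma,k_\Sigma)$ on $\Sigma\setminus\Gamma$.

A **development** is a metric defined near $\{0\}\times\Sigma$ in $\mathbb R\times\Sigma$ which induces the data, is conic along $\mathbb R\times\Gamma$, and is Ricci-flat elsewhere. For a **formal development** we require only $\mathrm{Ric}=O(t^\infty)$, meaning that it vanishes to infinite order at $t=0$. Data are **admissible** if they have a formal development. This is the usual corner compatibility condition, and it is clearly necessary for existence.

**Theorem 1.** *Let all cone angles lie in $(0,2\pi)$.*

1. *Admissible data have a development.*
2. *Any two developments of the same data are isometric on neighbourhoods of $\Sigma$, strings included, by a map fixing $\Sigma$.*
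3. *Suppose the Taylor coefficients at $t=0$ of a sequence of formal developments converge to those of a development $g$, in the topology of (1.1). Then the corresponding data eventually have developments on a fixed neighbourhood of $\{0\}\times\Gamma$, and these converge to $g$, possibly with smaller $\delta$.*
4. *If $\beta\le\frac12$, the curvature of a development is bounded. If $\beta>\frac12$, its Weyl scalars in a frame adapted to the string satisfy*
$$\Psi_0=p_+(t,y)\,w^{\nu-2}+O(1),\quad \Psi_4=p_-(t,y)\,\bar w^{\nu-2}+O(1),\quad \Psi_1,\Psi_2,\Psi_3=O(1),$$
*with $p_\pm$ smooth.*

The next theorem gives existence for long enough that incoming radiation hits the string and scatters.

**Theorem 2.** *Let $0<\beta<1$, $c>1$ and $0<d<T<R/c$.*

1. *There are $N$ and $\varepsilon>0$ with the following property. Take smooth vacuum data on $\{r\le R\}$ which equal the data of $g_0$ for $r\le d$ and are $\varepsilon$-close to them in $C^N$. Then they are induced by a conic vacuum metric on the whole region $\{0\le t\le T,\ r\le R-ct\}$.*
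2. *Let $\beta>\frac12$ and $d<d'<T$. There are such data, arbitrarily close to flat in $C^\infty$, for which the curvature is unbounded in $\{t+r\le d'\}$.*

So in the physical regime, where $\beta$ is close to 1, bounded curvature is not preserved by the evolution.

### Method

Following Friedrich [5,6], we treat the frame, connection and Weyl tensor as independent unknowns. Three ingredients make this work at a cone.

First, we embed the Bianchi equations in a Dirac system and choose the self-adjoint extension that propagates the constraints.

Second, we recover the geometry from the curvature by integrating *away from the string*, because the curvature is integrable in $r$ but unbounded. The geometry of $S$ is determined by an average over a tube, which avoids taking a trace on $S$.

Third, the radial integration meets the failure of Hardy's inequality in two dimensions, but loses only the square root of a logarithm. We absorb this loss by an iteration in the spirit of Nash–Moser, and by a uniqueness argument in the spirit of Yudovich [22].

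## 2. Preliminaries

### Norms

Fix $R$, $c>1$ and $T_0<R/c$, and put $r_0=R-cT_0$. We work on
$$\mathcal U=\{0\le t\le T,\ 0<r\le R-ct\},\qquad T\le T_0 .$$
Decrease $\delta<\frac14$ until the discrete set $\nu\mathbb Z+\{-2,\dots,2\}$ misses $(-1,2\delta-1]\cup(0,2\delta]$. Put $\delta'=\delta/2$. For $\gamma\ge0$ define
$$|u|_{k,s}=\max_{|\alpha|\le k}\sup_{\mathcal U}r^{-s}|Z^\alpha u|,\qquad 
\|u\|_{k,s}^2=\sum_{|\alpha|\le k}\int_{\mathcal U}e^{-2\gamma t}r^{-2s}|Z^\alpha u|^2\,dt\,dy\,d\varphi\,\frac{dr}r .$$
We write $\|\cdot\|^0$ when $\gamma=0$, so $\|\cdot\|^0_{0,-1}$ is the ordinary $L^2$ norm. Let $\mathcal H^s$ be the space on which all the norms $\|\cdot\|_{k,s}$ are finite. Then $\mathcal H^s\subset\mathcal A^s\subset\mathcal H^{s'}$ for $s'<s$. Constants in norm estimates are independent of $T$ and $\gamma$.

For $u=O(t^\infty)$ we have
$$\gamma\|u\|_{k-1,s}\le\|u\|_{k,s},\qquad |u|_{k,s}\lesssim\|u\|^0_{k+3,s},\qquad \|u\|^2_{k,\delta-1}\lesssim\|u\|_{0,-1}\|u\|_{2k,2\delta-1}.\tag{2.1}$$
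The first inequality is integration by parts in $t$. For the others, extend $u$ by zero to $t\ge-1$ and cut the domain into shells $\mathcal Q$ of unit size in $\log r$. These are uniformly Lipschitz, so the Sobolev and interpolation inequalities hold on them uniformly. So does the Gagliardo–Nirenberg–Moser inequality
$$\Big\|\prod_i Z^{\alpha_i}f_i\Big\|_{L^2(\mathcal Q)}\lesssim\sum_i\|f_i\|_{H^k(\mathcal Q)}\prod_{j\ne i}\|f_j\|_{L^\infty(\mathcal Q)},\qquad \sum|\alpha_i|\le k.\tag{2.2}$$
To insert the weight $e^{-\gamma t}$ in an $L^2$ estimate, apply it on $\{t\le\tau\}$ and integrate its square against $2\gamma e^{-2\gamma\tau}d\tau$.

### Cartan connections

Let $\mathfrak g=\mathbb R^4\rtimes\mathfrak{so}(1,3)$. A coframe $\theta$ and a metric connection $\omega$ form a $\mathfrak g$-valued 1-form $A=(\theta,\omega)$, with curvature
$$F(A)=dA+\tfrac12[A\wedge A]=(d\theta+\omega\wedge\theta,\ d\omega+\omega\wedge\omega).$$
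The flat cone is $A_0=(dx,0)$.

Let $\mathfrak h\subset\mathfrak g$ be spanned by the $x^0$ and $x^1$ translations, the $01$-boost and the $23$-rotation. Since $\beta\notin\mathbb Z$, this is exactly the subspace fixed by rotation through $2\pi\beta$.

For a $\mathfrak g$-valued form $a$, let $a^\perp$ be its $x^2,x^3$ translation part. Let $\hat a$ be obtained from $a$ by replacing $a^\perp$ with $a^\perp/r$. Let $\mathcal X$ be the space of 1-forms $a_S+a'$, where $a_S$ is a smooth $\mathfrak h$-valued form on $S$, $a'\in\mathcal A^\delta$, and the translation part of $a'$ lies in $\mathcal A^1$.

Put $X=(0,0,x^2,x^3)$. Every conic metric has an orthonormal coframe and Levi-Civita connection of the form
$$\theta=\theta_S+dX+\omega_SX+\mathcal A^{1+\delta},\qquad \omega=\omega_S+\mathcal A^\delta,\tag{2.3}$$
where $(\theta_S,\omega_S)$ is an $\mathfrak h$-valued form on $S$.

To see this, take an oriented orthonormal coframe $\theta_S$ of $g_S$ with $\theta_S^0$ a positive multiple of $dt$. Form $\omega_S$ from its connection and from $\varpi$, and put $\vartheta=\theta_S+dX+\omega_SX$. Normalize $\vartheta^0$, project the other three forms orthogonally to it, and multiply them by the inverse square root of their Gram matrix. This gives $\theta=\vartheta+\mathcal A^{1+\delta}$. Since $d\theta+\omega_S\wedge\theta\in\mathcal A^\delta$, the formula for $\omega$ follows. Conversely, a coframe of the form (2.3) defines a metric of the form (1.1).

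With this choice of coframe, the initial data determine the pullback of $A$ to $\{t=0\}$. In vacuum they also determine the Weyl tensor there, by the Gauss–Codazzi equations.

### The Bianchi system

Let $\mathbb S=\mathbb C^2$ be the Weyl spinors, with
$$\sigma^0=I,\quad\sigma^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\sigma^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\sigma^3=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.$$
Our unknown $\Phi=(\Psi,\chi)$ takes values in
$$\mathbb S\otimes\mathrm{Sym}^3\mathbb S=\mathrm{Sym}^4\mathbb S\oplus\mathrm{Sym}^2\mathbb S,$$
and the $\sigma^\mu$ act on the first factor. Its components are four pairs $(u_j,v_j)$, $j=0,\dots,3$. Their angular frequencies in $\varphi$ lie in
$$\nu\mathbb Z+j-2\ \text{ for }u_j,\qquad \nu\mathbb Z+j-1\ \text{ for }v_j.\tag{2.4}$$
Up to constants, the components of $\chi$ are $v_j-u_{j+1}$, $j=0,1,2$. We call $\Phi$ *symmetric* if $\chi=0$. In that case $(u_j,v_j)=(\Psi_j,\Psi_{j+1})$.

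We use two standard algebraic facts [16]. Weyl tensors $W$ correspond, real-linearly and equivariantly, to spinors $\Psi\in\mathrm{Sym}^4\mathbb S$. For any metric connection, $\nabla_{[\lambda}W_{\mu\nu]\rho\sigma}$ and $\sigma^\mu\nabla_\mu\Psi$ are linear functions of each other.

Let $e_\mu$ be the frame dual to $\theta$, and set
$$\mathcal W(\theta,\Phi)=\big(0,\tfrac12W(\Psi)^\mu{}_{\nu\rho\sigma}\theta^\rho\wedge\theta^\sigma\big),\qquad L_A=\sigma^\mu\nabla_{e_\mu}.$$
The vacuum equations are $F(A)=\mathcal W(\theta,\Psi)$, and they imply $L_A\Psi=0$. For the flat cone,
$$L_0=\partial_t+\sigma^1\partial_y+D,\qquad D(u_j,v_j)=2(\partial_wv_j,\partial_{\bar w}u_j).$$
The vector fields $r\partial_2$ and $r\partial_3$ are combinations of the $Z_i$. Hence, for $A-A_0\in\mathcal X$ small,
$$L_A=L_0+\sum_{i=1}^4M_iZ_i+M_0,\qquad M_1,\dots,M_4\text{ Hermitian}.\tag{2.5}$$
The coefficients $M$ are smooth functions of $\widehat{A-A_0}$, $r$ and $\varphi$, and they vanish when $A=A_0$.

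### Scaling

Define
$$N_k(A,\Phi)=|\widehat{A-A_0}|_{k,0}+|\Phi|_{k,\delta-1}.$$
Given a conic metric, use Gaussian coordinates on $S$ to arrange $\theta_S=(dt,dy)$ at $t=0$. Pull back by $(t,y,r)\mapsto\lambda(t,y,r)$, and multiply $\theta$ by $\lambda^{-1}$ and $\Phi\in\mathcal A^{\delta-1}$ by $\lambda^2$. By (2.3),
$$N_k\to0\ \text{ on }\mathcal U\text{ as }\lambda\to0.\tag{2.6}$$
The period $\ell$ grows under this scaling. Our smallness threshold for $N_0$ will be independent of $\ell$.

## 3. Linear theory

The first lemma is an indicial root computation, as in [13].

**Lemma 3.** *(a) If $\psi,D\psi\in\mathcal H^{-1}$, then $\|\psi\|_{k,2\delta-1}\lesssim\|\psi\|_{k,-1}+\|D\psi\|_{k,-1}$.*

*(b) If $\psi,D\psi\in\mathcal A^{\delta-1}$, then each component of $\psi$ is a function of $(t,y)$ plus an element of $\mathcal A^{\delta'}$. When $\nu<2$ there are also the extra terms*
$$w^{\nu-2}\text{ in }u_0,\qquad \bar w^{\nu-2}\text{ in }v_3,\qquad \bar w^{1-\nu}\text{ in }v_0,\qquad w^{1-\nu}\text{ in }u_3 .$$
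*All coefficients are smooth in $(t,y)$. The coefficients and remainder depend continuously on $(\psi,D\psi)$.*

*Proof.* Cut off to $r<r_0$. The Fourier mode $f_m(r)e^{im\varphi}$ of $u_j$ satisfies $(r\partial_r-m)f_m=g_m$, where $g=2\bar w\partial_{\bar w}u_j$. Suppose $g\in\mathcal H^s$, where $s$ is not one of the frequencies. Then
$$f_m=-\int_r^\infty(r/r')^mg_m\frac{dr'}{r'}\quad(m>s),\qquad f_m=c_mr^m+\int_0^r(r/r')^mg_m\frac{dr'}{r'}\quad(m<s).$$
The integrals are convolutions in $\log r$. They commute with $Z$ and have norm $|m-s|^{-1}$ on $r^sL^2(dr/r)$. Since $\psi\in L^2$, we have $c_m=0$ for $m\le-1$. The finitely many remaining $c_m$ are bounded by the norms of the other terms in the formula.

The argument for $v_j$ is the conjugate one, with exponents $-m$.

For (a), take $s=2\delta-1$; there is no exponent in $(-1,s]$. For (b), take $s=\delta'$. By (2.4) and $\nu>1$, the only exponents in $(-1,0)$ are the four listed. ∎

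We select the boundary behaviour
$$\mathcal D=\{\psi:\ \psi,D\psi\in\mathcal A^{\delta-1},\ \ v_0,u_3\in\mathcal A^0\}.$$
Lemma 3(b) has three consequences.

* For $\psi\in\mathcal D$, only $u_0$ and $v_3$ can be unbounded.
* For $\psi\in\mathcal D$, the part $\chi$ satisfies $\chi\in\mathcal A^0$ and $\partial\chi\in\mathcal A^{\delta'-1}$, where $\partial$ is the Cartesian gradient.
* For symmetric $\psi$, the condition on $v_0,u_3$ is automatic, because $v_0=u_1$ and $u_3=v_2$.

The Weyl spinor of a conic vacuum metric lies in $\mathcal A^{\delta-1}$ by (2.3). So does $D\Psi$, by (2.5). Hence $\Psi\in\mathcal D$, and **Theorem 1(4) follows.**

**Lemma 4.** *Let $L$ have the form (2.5), with $M\in\mathcal A^0$ and $|M|_{0,0}$ small in terms of $R$ and $c$.*

*(a) If $\psi\in\mathcal D$ vanishes at $t=0$, then $\gamma\|\psi\|_{0,-1}\le C\|L\psi\|_{0,-1}$ for $\gamma\ge C$. Here $C$ depends on $|M|_{1,0}$.*

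*(b) Let $M=\bar M+M'$, and let $M'$ and $\psi\in\mathcal D$ be $O(t^\infty)$. For $k\ge1$ and $\gamma\ge C_k$,*
$$\gamma\|\psi\|_{k,-1}+\|D\psi\|_{k-1,-1}\le C_k\big(\|L\psi\|_{k,-1}+|\psi|_{1,\delta-1}\|M'\|_{k,-\delta'}\big).$$
*Here $C_k$ depends on $|\bar M|_{k,0}$ and $|M'|_{1,0}$.*

*(c) If $f\in\mathcal A^{\delta-1}$ is $O(t^\infty)$, then $L\psi=f$ has a solution $\psi\in\mathcal D$ which is $O(t^\infty)$.*

*Proof.* (a) Integrate $\operatorname{Re}\langle L\psi,e^{-2\gamma t}\psi\rangle$ over $\mathcal U\cap\{r>s\}$. The top and outer boundaries are spacelike and contribute with the good sign. The flux of $D$ through $r=s$ is a sum of terms of size $s|u_j||v_j|$. One factor in each is bounded, so this flux is $O(s^\delta)$. The flux of $M_iZ_i$ is $O(s^2|\psi|^2)=O(s^{2\delta})$. Let $s\to0$.

(b) Let $J$ be the Lie derivative along $\partial_\varphi$. It differs from $\partial_\varphi$ by a constant matrix. The operators $\partial_t,\partial_y,J,r\partial_r$ preserve $\mathcal D$. The first three commute with $L_0$, while
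$$[L_0,r\partial_r]=D=L-\partial_t-\sigma^1\partial_y-M_iZ_i-M_0.$$
Apply (a) after commuting with at most $k$ of these operators. The resulting terms, and also $\|D\psi\|_{k-1,-1}$, are bounded by $\|L\psi\|_{k,-1}+\|\psi\|_{k,-1}$ and by the norms of products
$$Z^{\alpha}M'\,Z^{\alpha'}\psi,\qquad |\alpha|,|\alpha'|\le k,\quad|\alpha|+|\alpha'|\le k+1 .$$
If one factor is undifferentiated, estimate it pointwise. Otherwise apply (2.2) to $ZM'$ and $Z\psi$. Either way the product is bounded by $\|\psi\|_{k,-1}+|\psi|_{1,\delta-1}\|M'\|_{k,-\delta'}$. Now take $\gamma$ large.

(c) Extend $M$ and $f$ to all $r>0$ with bounded support, keeping $M$ small and $f=O(t^\infty)$. The coefficient of $\partial_r$ in $L$ is $\sigma^r+rM_3$, where $\sigma^r=\sigma^2\cos\varphi+\sigma^3\sin\varphi$. The matrix
$$Q=(I+r\sigma^rM_3)^{-1/2}\in I+\mathcal A^1$$
preserves $\mathcal D$ and satisfies $Q^*(\sigma^r+rM_3)Q=\sigma^r$. Replacing $L$ by $Q^*LQ$, we may assume
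$$L=D+B_0\partial_t+B_1\partial_y+B_2J+B_3 .$$
Here $B_i\in\mathcal A^0$, the matrices $B_0,B_1,B_2$ are Hermitian, and $B_0\ge\frac12$.

Realize $D$ as a skew-adjoint operator on the spatial $L^2$ space as follows. For $j=0,1$, take the closure of $\partial_w$ on compactly supported $v_j$, and minus its adjoint on $u_j$. For $j=2,3$, take the closure of $\partial_{\bar w}$ on compactly supported $u_j$, and minus its adjoint on $v_j$. On the resulting domain $v_0$ and $u_3$ have transversal gradient in $L^2$, since $\|\partial_wf\|_{L^2}=\|\partial_{\bar w}f\|_{L^2}$ for compactly supported $f$.

This realization commutes with translations and rotations. Let $\Pi_n$ be the joint spectral projection of $iD,i\partial_y,iJ$ to $[-n,n]^3$. Solve the Hilbert space ODE
$$\Pi_nL\psi_n=\Pi_nf,\qquad \psi_n=\Pi_n\psi_n,\qquad \psi_n(0)=0.$$
The operators $\partial_t,\partial_y,J$ commute with $D$ and $\Pi_n$. So the usual energy estimate bounds all such derivatives of $\psi_n$ in $L^2$, uniformly in $n$. The equation then bounds the same derivatives of $D\psi_n$.

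A weak limit $\psi$ solves $L\psi=f$, is $O(t^\infty)$, and takes values in the domain of $D$. Solving the equation for $r\partial_r\psi$ and iterating gives $\psi,D\psi\in\mathcal H^{-1}$ on $\mathcal U$. By Lemma 3(a) and the equation, $\psi,D\psi\in\mathcal A^{\delta-1}$. Finally, the terms of size $r^{1-\nu}$ in Lemma 3(b) are absent, because their gradients are not in $L^2$. ∎

## 4. Recovering the geometry from the curvature

### A homotopy operator

Let $m_s(t,y,w)=(t,y,sw)$. Fix a rotation-invariant smooth probability measure on the annulus $\{r_0/2<r<r_0\}$. For a $\mathfrak g$-valued form $F$, let $PF$ be the form on $S$ obtained by taking the $\mathfrak h$-part, keeping only the components in $dt$ and $dy$, and averaging over the annulus. Then $P^2=P$ and $Pd=dP$. Define
$$K_rF=\int_0^1m_s^*(\iota_{r\partial_r}F)\frac{ds}s,\qquad K_tF=\int_0^t\iota_{\partial_t}F\,dt',\qquad K=(1-P)K_r+K_tP .$$
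Every 1-form $a=KF$ satisfies the gauge conditions
$$a(\partial_r)=0,\qquad (Pa)(\partial_t)=0,\qquad (Pa)|_{t=0}=0.\tag{4.1}$$
Conversely,
$$a\in\mathcal X\text{ and (4.1)}\quad\Longrightarrow\quad K\,da=a.\tag{4.2}$$
Indeed, Cartan's formula gives $K_rda=a-a_S$ and $K_tPda=Pa$, and $(1-P)a_S=0$.

We have $|K_rF|\lesssim\int_0^r|F|\,dr'$, and $K_r$ maps $\mathcal A^{s-1}$ to $\mathcal A^s$ for $s>0$. Put
$$\|F\|_*=\Big\|e^{-\gamma t}\int_0^{R-ct}|F|\,dr\Big\|_{L^2(dt\,dy\,d\varphi)}.$$
Since $r^{\delta'}\in L^2(dr/r)$, we obtain
$$|KF|_{0,0}\le C_0|F|_{0,\delta-1},\qquad\|KF\|_{0,-\delta'}\le C_0\|F\|_*,\tag{4.3}$$
with $C_0$ independent of $\ell$. The same holds for $(1-P)K_r$.

The components of $K_rF$ are sums of terms $\int_0^1s^px^iF_{i\cdots}(t,y,sw)\,ds$ with $i\in\{2,3\}$ and $p\ge0$, and $Z$ commutes with the substitution $w\mapsto sw$. So for $F=O(t^\infty)$, (4.3) also bounds $Z^\alpha KF$ by $Z^\alpha F$ *with the same constant* $C_0$, plus terms with fewer derivatives of $F$. Minkowski's inequality gives
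$$|K_rF|_{k,1}\lesssim|F|_{k,0},\qquad\|K_rF\|_{k,1-\delta'}\lesssim\|F\|_{k,-\delta'}.\tag{4.4}$$
Finally, Cauchy–Schwarz gives, for every $n\ge1$,
$$\|F\|_*\lesssim\|F\|_{0,\delta'-1},\qquad 
\|F\|_*\lesssim\sqrt n\,\|F\|_{0,-1}+e^{-\delta'n}|F|_{0,\delta'-1}.\tag{4.5}$$
For the second bound, split the integral at $r=e^{-n}$. Its last term is absent if $F=0$ for $r<e^{-n}$.

### The reduced system

A **reference** is a torsion-free $\bar A=(\bar\theta,\bar\omega)$ of the form (2.3), together with a symmetric $\bar\Phi\in\mathcal D$, such that the errors
$$E_1=\mathcal W(\bar\theta,\bar\Phi)-F(\bar A),\qquad E_2=L_{\bar A}\bar\Phi$$
are $O(t^\infty)$. Put $\mathsf e_k=|E_1|_{k,\delta-1}+|E_2|_{k,\delta-1}$.

We seek $A=\bar A+a$, with $a=(h,b)$, and $\Phi=\bar\Phi+\psi$. The equation $F(A)=\mathcal W(\theta,\Phi)$ reads $da=G(a,\psi)$, where
$$G(a,\psi)=\mathcal W(\bar\theta+h,\bar\Phi+\psi)-F(\bar A)-[\bar A\wedge a]-\tfrac12[a\wedge a].$$
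The translation part of $G$ is $\bar\omega\wedge\bar\theta-\omega\wedge\theta$. The **reduced system** is
$$a=KG(a,\psi),\qquad L_{\bar A+a}(\bar\Phi+\psi)=0.\tag{4.6}$$

**Lemma 5.** *There is $\varepsilon_0>0$, independent of $\ell$ and $T$, such that the following holds whenever $N_0(\bar A,\bar\Phi)$, $\mathsf e_0$ and $|\psi|_{0,\delta-1}$ are at most $\varepsilon_0$. Constants $C_k$ may depend on $N_{k+1}(\bar A,\bar\Phi)$.*

*(a) If $\psi\in\mathcal A^{\delta-1}$ is $O(t^\infty)$, then $a=KG(a,\psi)$ has a solution $a(\psi)\in\mathcal X$ which is $O(t^\infty)$. It satisfies $|\hat a|_{0,0}\lesssim\varepsilon_0$ and*
$$|\hat a|_{k,0}\le C_k(\mathsf e_k+|\psi|_{k,\delta-1}),$$
*where $C_k$ also depends on a bound for $|\psi|_{k,\delta-1}$.*

*(b) Any two solutions $(a,\psi),(a',\psi')\in\mathcal X\times\mathcal A^{\delta-1}$ of this equation with this smallness satisfy*
$$\|\hat a-\hat a'\|_{0,-\delta'}\lesssim\|\psi-\psi'\|_*.$$

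*(c) In (a), suppose that $\psi=0$ for $r<e^{-n}$. For $\gamma\ge C_k\sqrt n$,*
$$\|\hat a\|_{k,-\delta'}\le C_k\big(\mathsf e_k+\sqrt n\,\|\psi\|_{k,-1}\big).$$
*Here $C_k$ is independent of $n$ and depends on $\psi$ only through a bound for $|\psi|_{1,\delta-1}$.*

*Proof.* Use the norm $|(h,b)|=\kappa|h|+|b|$ on $\mathfrak g$. The constant $C_0$ can be taken independent of $\kappa$, since $K$ acts separately on the two parts. The only part of $\partial_aG$ that is not small is the map $b\mapsto -b\wedge dx$ into the translations. So for $|a|\lesssim\varepsilon_0$,
$$|\partial_aG|\le(C\kappa+C_\kappa\varepsilon_0)\,r^{\delta-1}.\tag{4.7}$$
Choose $\kappa$ small, and then $\varepsilon_0$. By (4.3) and the first bound in (4.5), $K\circ\partial_aG$ has norm at most $\frac12$ for both $|\cdot|_{0,0}$ and $\|\cdot\|_{0,-\delta'}$.

(a) The Picard iterates $a^{(p)}$ starting at $0$ converge uniformly. For $|\alpha|=k$, the only term of $Z^\alpha G$ with $k$ derivatives on $a$ is $\partial_aG\cdot Z^\alpha a$. By induction on $k$,
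$$|Z^\alpha a^{(p+1)}|_{0,0}\le\tfrac12|Z^\alpha a^{(p)}|_{0,0}+C_k\big(\mathsf e_k+|\psi|_{k,\delta-1}+|a^{(p)}|_{k-1,0}\big).$$
So the limit lies in $\mathcal A^0$, is $O(t^\infty)$, and obeys the stated bound without the hat. Then $G\in\mathcal A^{\delta-1}$, with translation part in $\mathcal A^0$, and hence $a=KG\in\mathcal X$.

Since $a^\perp=K_rG^\perp$, (4.4) upgrades the estimate for $a$ to one for $\hat a$. The same step, with (2.2), applies in (b) and (c).

(b) Subtract the two equations and use the contraction property.

(c) Consider the other terms of $Z^\alpha G$, and the lower derivatives of $G$. Apart from derivatives of $E_1$, each is a reference coefficient times a product of derivatives of $a$ and at most one derivative of $\psi$. No factor $a$ carries $k$ derivatives. Apply (2.2). When the total order is $k$ and two factors are differentiated, apply it to the first derivatives of those two factors.

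The terms without $\psi$ are then bounded in $\|\cdot\|_{0,\delta'-1}$ by $C_k\|a\|_{k-1,-\delta'}$. The terms with $\psi$ are supported in $r\ge e^{-n}$, and are bounded in $\|\cdot\|_{0,-1}$ by $C_k(\|\psi\|_{k,-1}+\|a\|_{k-1,-\delta'})$. By (4.3) and (4.5),
$$\|a\|_{k,-\delta'}\le\tfrac12\|a\|_{k,-\delta'}+C_k\big(\mathsf e_k+\sqrt n\|\psi\|_{k,-1}+\sqrt n\|a\|_{k-1,-\delta'}\big).$$
The first inequality in (2.1) absorbs the last term. ∎

The next proposition is the core of the paper. It is proved in Sections 5 and 6.

**Proposition 6.** *Suppose a reference has $N_0\le\varepsilon_0$ and $N_{18}\le C_*$. Suppose $\mathsf e_{17}$ is sufficiently small in terms of $C_*$ and $\ell$, independently of $T\le T_0$. Then there is a conic vacuum metric on $\mathcal U$ with connection $\bar A+a$ and Weyl spinor $\bar\Phi+\psi$. The corrections $a$ and $\psi$ are $O(t^\infty)$ and satisfy*
$$|\hat a|_{k,0}+|\psi|_{k,\delta-1}\le C_k\,\mathsf e_{2k+7}^{1/2},$$
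*where $C_k$ depends on $\ell$ and $N_{2k+8}$.*

## 5. Solving the reduced system

Let $\zeta_n(r)=\zeta(e^nr)$, where $\zeta$ is a cutoff equal to $0$ on $(0,1]$ and to $1$ on $[e,\infty)$. Start from $\psi_1=0$. Given $\psi_n$, put
$$a_n=a(\zeta_n\psi_n),\qquad L_n=L_{\bar A+a_n}.$$
Use Lemma 4(c) to define $\psi_{n+1}\in\mathcal D$ by
$$L_n\psi_{n+1}=-L_n\bar\Phi=-E_2-(L_n-L_{\bar A})\bar\Phi .$$
Assume inductively that
$$|\psi_j|_{5,\delta-1}\le\varepsilon_0\qquad(j\le n).\tag{5.1}$$
All constants below are independent of $n$.

**Low norms.** By Lemma 5(a), the coefficients of $L_j$, $j\le n$, are bounded in $|\cdot|_{5,0}$. Apply Lemma 4(b) with $M'=0$ and $k=5$, then Lemma 3(a) and (2.1). This gives $|\psi_{j+1}|_{1,\delta-1}\le C$.

**High norms.** Now apply Lemma 4(b) with $\bar M$ the coefficients of $L_{\bar A}$. By (2.2), $\|M'\|_{k,-\delta'}\lesssim\|\hat a_j\|_{k,-\delta'}$. Lemma 5(c) then gives
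$$\gamma\|\psi_{j+1}\|_{k,-1}+\|D\psi_{j+1}\|_{k-1,-1}\le C_k\big(\mathsf e_k+\sqrt j\,\|\psi_j\|_{k,-1}\big),\qquad j\le n.$$
Take $\gamma$ to be a large multiple of $\sqrt n$, depending on $k$. By induction on $j$, the left side is at most $2C_k\mathsf e_k$. Removing the time weight and using Lemma 3(a), we obtain
$$\|\psi_j\|^0_{k-1,2\delta-1}\le C_k\,\mathsf e_k\,e^{C_k\sqrt n},\qquad j\le n+1.\tag{5.2}$$

**Differences.** Let $d_j=\|\psi_{j+1}-\psi_j\|_{0,-1}$. For $j\geq2$,
$$L_j(\psi_{j+1}-\psi_j)=-(L_j-L_{j-1})(\bar\Phi+\psi_j).$$
Lemmas 4(a) and 5(b), together with (4.5), give
$$\gamma d_j\lesssim\|\zeta_j(\psi_j-\psi_{j-1})\|_*+\|(\zeta_j-\zeta_{j-1})\psi_{j-1}\|_*\lesssim\sqrt j\,d_{j-1}+e^{-\delta j}.$$
With $\gamma$ a large multiple of $\sqrt n$, we get $d_j\le\frac14d_{j-1}+e^{-\delta j}$. Since $d_1\le C$, it follows that
$$\|\psi_{n+1}-\psi_n\|^0_{0,-1}\le Ce^{C\sqrt n-\delta n}.\tag{5.3}$$

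**Convergence.** Interpolate between (5.2) and (5.3) using (2.1):
$$|\psi_{n+1}-\psi_n|_{k,\delta-1}\le C_k\,\mathsf e_{2k+7}^{1/2}\,e^{C_k\sqrt n-\delta n/2}.$$
The right side is summable in $n$. For $k=5$ and $\mathsf e_{17}$ small, this proves (5.1) for $n+1$ and closes the induction. For general $k$ it shows that $\psi_n\to\psi$ in $\mathcal A^{\delta-1}$, with the bound in Proposition 6.

Put $a=a(\psi)$. By Lemma 5, the $\hat a_n$ are bounded in $\mathcal A^0$ and converge to $\hat a$ in $\|\cdot\|_{0,-\delta'}$. So $(a,\psi)$ solves (4.6). The equations bound $D\psi_n$ in $\mathcal A^{\delta-1}$, so $\psi\in\mathcal D$ by Lemma 3(b).

## 6. The solution satisfies Einstein's equations

Write $\Phi=(\Psi,\chi)$ and
$$\mathcal Z=(\Theta,\Omega)=F(A)-\mathcal W(\theta,\Phi)=da-G .$$
We must show that $\chi=0$ and $\mathcal Z=0$. Both are $O(t^\infty)$. Since $a\in\mathcal X$ and $\Phi\in\mathcal D$,
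$$\Theta,\chi\in\mathcal A^0,\qquad\Omega\in\mathcal A^{\delta-1},\qquad\partial\chi\in\mathcal A^{\delta'-1}.$$

**Step 1: the derivative of $\mathcal Z$.** The identity $dF+[A\wedge F]=0$ gives
$$d\mathcal Z+[A\wedge\mathcal Z]=-d\mathcal W-[A\wedge\mathcal W].$$
The translation part of the right side vanishes by the cyclic symmetry of $W$. Its Lorentz part consists of $\nabla_{[\lambda}W_{\mu\nu]\rho\sigma}$ and terms $W\cdot\Theta$. Because $L_A\Phi=0$, the former is linear in $\nabla\chi$. Therefore
$$|d\mathcal Z|\le(C\kappa+C_\kappa\varepsilon_0)r^{\delta-1}|\mathcal Z|+C(|\chi|+|\partial\chi|),\qquad|d\Theta|\lesssim|\mathcal Z|.\tag{6.1}$$
The same identity shows that $d\mathcal Z\in\mathcal A^{\delta'-1}$, since $\Theta\in\mathcal A^0$.

**Step 2: $\mathcal Z$ is controlled by $\chi$.** By (4.2), $K\mathcal Z=a-KG=0$. Applying $P$ gives $K_tP\mathcal Z=0$. Since $S$ is two-dimensional, $P\mathcal Z=0$.

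It follows that $K_r\mathcal Z=PK_r\mathcal Z$. The left side tends to $0$ as $r\to0$, and the right side is independent of $r$. So $K_r\mathcal Z=0$, and its Lie derivative along $r\partial_r$ gives $\iota_{r\partial_r}\mathcal Z=0$. By Cartan's formula,
$$m_s^*\mathcal Z\longrightarrow\mathcal Z_0:=\mathcal Z-K_rd\mathcal Z\qquad(s\to0),$$
locally smoothly in $r>0$.

The components of $m_s^*\mathcal Z$ involving $dx^2$ or $dx^3$ are $O(s^\delta)$, so $\mathcal Z_0=z\,dt\wedge dy$. Likewise $d\mathcal Z_0=\lim m_s^*d\mathcal Z=0$. Hence $z$ is locally constant in $w$. It is therefore fixed by the holonomy, so it lies in $\mathfrak h$, and $\mathcal Z_0=P\mathcal Z_0$. Together with $P\mathcal Z=0$, this gives
$$\mathcal Z=(1-P)K_r\,d\mathcal Z .$$
In particular $\mathcal Z$ is bounded, and $\Theta^\perp=K_rd\Theta^\perp$.

Now use (4.3), (4.4) and (6.1). The first term of (6.1) is absorbed, like (4.7), by the choice of $\kappa$ and $\varepsilon_0$. Put $\mathcal E=\|\chi\|_{0,-1}+\|\partial\chi\|_{0,-1}$. By (4.5),
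$$\|\hat{\mathcal Z}\|_{0,-\delta'}\lesssim\sqrt n\,\mathcal E+e^{-\delta'n}\qquad\text{for all }n\ge1.\tag{6.2}$$

**Step 3: a wave equation for $\chi$.** Apply the conjugate Weyl operator to $L_A\Phi=0$. The symmetric part of the second derivative gives the wave operator $\eta^{\mu\nu}\nabla^2_{\mu\nu}\Phi$, where $\eta$ is the Minkowski metric. The antisymmetric part is given by the Ricci identity
$$\nabla^2_{\mu\nu}\Phi-\nabla^2_{\nu\mu}\Phi=(W+\Omega)_{\mu\nu}\cdot\Phi-\Theta^\lambda{}_{\mu\nu}\nabla_\lambda\Phi .$$
Project onto $\mathrm{Sym}^2\mathbb S$. The term $W(\Psi)\cdot\Psi$ drops out by Lorentz equivariance, because $\mathrm{Sym}^2\mathbb S$ occurs in neither of
$$\mathrm{Sym}^2(\mathrm{Sym}^4\mathbb S)=\mathrm{Sym}^8\mathbb S\oplus\mathrm{Sym}^4\mathbb S\oplus\mathbb C,\qquad \mathrm{Sym}^4\mathbb S\otimes\mathrm{Sym}^4\bar{\mathbb S}.$$

We have $\Phi,\nabla_0\Phi,\nabla_1\Phi=O(r^{\delta-1})$ and $\nabla_2\Phi,\nabla_3\Phi=O(r^{\delta-2})$. The last two are multiplied by $\Theta^\perp$, which is $O(r|\hat{\mathcal Z}|)$. Also, $\omega$ and $\partial\theta$ are bounded, and $\partial\omega=O(r^{\delta-1})$. So, with $g=\eta_{\mu\nu}\theta^\mu\theta^\nu$,
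$$|g^{\mu\nu}\partial_\mu\partial_\nu\chi|\lesssim|\partial\chi|+r^{\delta-1}\big(|\chi|+|\hat{\mathcal Z}|\big).$$

The metric $g$ is close to $g_0$ and has bounded first derivatives. Apply the standard energy estimate with multiplier $e^{-2\gamma t}\partial_t\bar\chi$. The flux through $r=s$ is $O(s|\partial\chi||\partial_t\chi|)=O(s^{\delta'})$. The weighted Hardy inequality, valid because $\delta>0$, gives $\|r^{\delta-1}\chi\|_{0,-1}\lesssim\mathcal E$. With (6.2) we obtain
$$\gamma\mathcal E\lesssim\sqrt n\,\mathcal E+e^{-\delta'n}.$$
Taking $\gamma=C\sqrt n$ with $C$ large yields
$$\|\chi\|^0_{0,-1}\lesssim e^{CT\sqrt n-\delta'n}\longrightarrow0.$$
So $\chi=0$, and then $\mathcal Z=0$ by (6.2). Thus $\omega$ is the Levi-Civita connection of $g$, and its curvature is a Weyl tensor. That is, $\mathrm{Ric}(g)=0$.

**Step 4: the metric is conic.** We already know $\omega=\omega_S+\mathcal A^\delta$. Since $a(\partial_r)=0$, we have $\theta(r\partial_r)=X+\mathcal A^{2+\delta}$ and $\omega(r\partial_r)\in\mathcal A^{1+\delta}$. So the translation part of $\iota_{r\partial_r}G$ is $b_SX+\mathcal A^{1+\delta}$. The equation $a=KG$ then gives
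$$h=h_S+b_SX+\mathcal A^{1+\delta}.$$
Hence $A$ has the form (2.3). This proves Proposition 6. ∎

## 7. Proof of Theorem 1

### Existence

Let $\bar g$ be a formal development, with connection $\bar A$ and Weyl spinor $\bar\Psi\in\mathcal A^{\delta-1}$. The Bianchi identity gives $L_{\bar A}\bar\Psi=O(t^\infty)$. By (2.5), each Taylor coefficient of $\bar\Psi$ at $t=0$ therefore lies in the Fréchet space of symmetric fields $u$ with $u,Du\in\mathcal A^{\delta-1}$.

Borel's lemma in that space gives a symmetric $\bar\Phi\in\mathcal D$ with the same Taylor series. Then $(\bar A,\bar\Phi)$ is a reference.

Rescale, using (2.6), so that $N_0\le\varepsilon_0$. With the scale fixed, $\mathsf e_{17}\to0$ as $T\to0$, by Taylor's formula. Proposition 6 gives a solution near the string for small $t\ge0$, and time reversal gives one for $t\le0$. Both agree with $\bar g$ to infinite order at $t=0$, so they join smoothly.

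On $\Sigma\setminus\Gamma$ the data have a development that is unique near the initial surface up to isometry [1,3]. Over an annular shell around each string it is isometric to our solution, by a map equal to the identity at $t=0$. Interpolating between that map and the identity with a cutoff in $r$ gives a diffeomorphism near $t=0$. This glues the solutions and proves (1).

### Continuous dependence

The map sending a smooth Fréchet-valued function of $t$ to its Taylor series is a continuous surjection of Fréchet spaces, so it is open. We can therefore choose the references for the given sequence so that they converge to the connection and Weyl spinor of $g$. All their errors $\mathsf e_k$ then tend to $0$.

Proposition 6 applies with a fixed scale and a fixed $T$, and the corrections tend to $0$. Hence $G\to0$ in $\mathcal A^{\delta-1}$. The equation $a=KG$ and Step 4 of Section 6 give convergence in the topology of (1.1). This proves (3).

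### Uniqueness

Let $A$ and $A'$ be the connections (2.3) of two developments of the same data, with $\theta_S=(dt,dy)$ at $t=0$. Their pullbacks to $\{t=0\}$ agree, and so do their Weyl spinors there. We seek a map $f$ and a Lorentz-valued function $\Lambda$ such that
$$A''=\big(\Lambda^{-1}f^*\theta',\ \Lambda^{-1}(f^*\omega')\Lambda+\Lambda^{-1}d\Lambda\big)$$
differs from $A$ by a form satisfying (4.1).

**The radial condition.** The equation $A''(\partial_r)=A(\partial_r)$ is the ODE
$$\theta'(\partial_rf)=\Lambda\,\theta(\partial_r),\qquad\partial_r\Lambda=\Lambda\,\omega(\partial_r)-\omega'(\partial_rf)\Lambda .$$
Let $q$ be a four-dimensional parameter consisting of a point $\tau\in S$, a boost parameter and a rotation angle. The last two define a Lorentz matrix $\Lambda_q$. Substitute
$$f=(\tau,0)+\Lambda_qX+r\xi,\qquad\Lambda=\Lambda_q+\Xi .$$
By (2.3), $\theta(\partial_r)=X/r+\mathcal A^{1+\delta}$ and $\omega(\partial_r)\in\mathcal A^\delta$, and likewise for $A'$. So the ODE becomes
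$$r\partial_r\xi+\xi=B\,\Xi+F_1,\qquad r\partial_r\Xi=F_2 .$$
Here $B$ is linear, independent of $r$, and smooth in the parameters $(t,y,\varphi,q)$. For small $(\xi,\Xi)$, the functions $F_1,F_2$ are $O(r)$, as are all their derivatives with respect to $r\partial_r$, $\xi$, $\Xi$ and the parameters. At $\xi=\Xi=0$ they lie in $\mathcal A^{1+\delta}$.

The integral form is
$$\Xi(r)=\int_0^1F_2(sr)\frac{ds}s,\qquad\xi(r)=\int_0^1(B\,\Xi+F_1)(sr)\,ds .$$
After substituting the first equation into the second, this is a contraction on $r^{1+\delta}L^\infty$ for small $r$. Differentiating it gives $\xi,\Xi\in\mathcal A^{1+\delta}$, smoothly in $q$.

The matrix $\Lambda^T\eta\Lambda-\eta$ solves a homogeneous linear ODE with bounded coefficients and vanishes at $r=0$. So $\Lambda$ is Lorentz. By uniqueness, the construction is compatible with the holonomy.

For any smooth function $q(t,y)$, the resulting $A''$ has the form (2.3), with
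$$A_S''=q^*\mathbf A,\qquad\mathbf A=\big(\Lambda_q^{-1}\theta_S',\ \omega_S'+\Lambda_q^{-1}d\Lambda_q\big).$$
Note that $\mathbf A$ is an $\mathfrak h$-valued coframe on the space of $q$.

**The averaged condition.** Let $P_\lambda$ be $P$ with the annulus shrunk by the factor $\lambda$. The equation $P_\lambda A''(\partial_t)=P_\lambda A(\partial_t)$ has the form
$$\big(\mathbf A+O(\lambda^\delta)\big)(\partial_tq)=A_S(\partial_t)+O(\lambda^\delta),$$
where the error terms are functions of $(t,y,q)$ that are small in $C^\infty$. For small $\lambda$ this is a regular ODE for $q$. Solve it with $\tau=(0,y)$ and zero boost and rotation at $t=0$. The solutions exist on a common time interval and are bounded in $C^\infty$, uniformly in $\lambda$.

At $t=0$ the pair $(\mathrm{id},I)$ solves the radial ODE, because the pullbacks of $A$ and $A'$ agree. So $f=\mathrm{id}$ and $\Lambda=I$ there. Also $\theta''_S=\theta_S+O(\lambda^\delta)$ at $t=0$. In polar coordinates, $f$ is therefore a $C^1$ diffeomorphism up to $r=0$ near $t=r=0$, and it is smooth for $r>0$.

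**Comparison.** Rescale by $\lambda$. The uniform bounds above give (2.6) for both $A$ and $A''$, so both have $N_0\le\varepsilon_0/2$ when $\lambda$ is small. Take $(A,\Psi)$ as the reference, and put $a=A''-A$ and $\psi=\Psi''-\Psi$.

Then $a\in\mathcal X$ satisfies (4.1) and $da=G(a,\psi)$, so $a=KG(a,\psi)$ by (4.2). Moreover $\psi\in\mathcal D$ vanishes at $t=0$, and
$$L_A\psi=-(L_{A''}-L_A)\Psi''.$$
Lemmas 4(a) and 5(b), together with (4.5), give
$$\gamma\|\psi\|_{0,-1}\lesssim\|\hat a\|_{0,-\delta'}\lesssim\sqrt n\,\|\psi\|_{0,-1}+e^{-\delta'n}.$$
Take $\gamma=C\sqrt n$ and let $n\to\infty$, as in Section 6. We get $\psi=0$ and then $a=0$. The same argument applies for $t\le0$.

So $f$ is an isometry near the string. Away from the string we use the classical isometry [1]. The two agree on the overlap, because a time-oriented isometry fixing $\Sigma$ is determined by the normal exponential map. The combined map is a local homeomorphism fixing $\Sigma$, so it is injective near $\Sigma$. This proves (2). ∎

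## 8. Proof of Theorem 2

**Part 1.** Solve the Einstein evolution equations for $-dt^2+g_t$ as a formal power series in $t$. The constraints and the contracted Bianchi identity give the remaining equations to infinite order.

Each Taylor coefficient is a smooth local expression in finitely many derivatives of the data. So if $N$ is large, Borel's lemma gives a formal development $\bar g$ with
$$\bar g=g_0\ \text{ for }r\le d,\qquad\|\bar g-g_0\|_{C^{20}}\lesssim\varepsilon.$$
Its connection and Weyl spinor form a reference with $N_{18}+\mathsf e_{17}\lesssim\varepsilon$. Apply Proposition 6 with $T_0=T$.

**Part 2.** Let $f$ be smooth, zero on $(-\infty,d]$ and positive on $(d,\infty)$. Solve
$$l_1''=\varepsilon fl_1,\qquad l_2''=-\varepsilon fl_2,\qquad l_1=l_2=1\ \text{ on }(-\infty,d].$$
The plane wave
$$-dt^2+(dx^2)^2+l_1(t+x^2)^2dy^2+l_2(t+x^2)^2(dx^3)^2$$
is an exact vacuum solution. Use its data at $t=0$ in the sector $|\varphi|<\pi/2$, and flat data elsewhere. Let $(A,\Psi)$ be the solution from Part 1.

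By Proposition 6, the coefficients of $L_A-L_0$ are $O(\varepsilon^{1/2})$. Lemma 4(b) with $M'=0$, applied to $L_A\psi=-L_A\bar\Phi$, gives $\|\Psi\|^0_{1,-1}\lesssim\varepsilon$. Therefore
$$\|L_0\Psi\|_{L^2}\lesssim\varepsilon^{3/2}.\tag{8.1}$$

At $t=0$ we have $\Psi=\varepsilon f(x^2)\Psi^{\rm lin}+O(\varepsilon^2)$ in the sector, and $\Psi=0$ outside it. Here $\Psi^{\rm lin}\neq0$ is constant and symmetric. The linearized Bianchi equation gives $(I+\sigma^2)\Psi^{\rm lin}=0$. So its first pair of components is $(u_0,v_0)=(C_1,-C_1)$, with $C_1\ne0$.

We test against a flat solution with the opposite boundary behaviour. Let $\mu=\nu-1\in(0,1)$. Let $\varrho$ be smooth, positive on $(d,d')$ and zero elsewhere. Define $V$ to have only the components
$$v_0=e^{i\mu\varphi}\int_0^\infty\varrho(t+r\cosh s)\cosh(\mu s)\,ds,$$
$$u_0=-e^{i(\mu-1)\varphi}\int_0^\infty\varrho(t+r\cosh s)\cosh((\mu-1)s)\,ds.$$
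These frequencies are allowed by (2.4). Up to phases, the two components of $L_0V$ are
$$r^{-1}\int_0^\infty\partial_s\big[\varrho(t+r\cosh s)\sinh(ms)\big]ds=0,\qquad m=\mu,\ \mu-1.$$
So $L_0V=0$. Also $V$ is supported in $\{t+r\le d'\}$, and $|V|\lesssim r^{-\mu}+r^{\mu-1}$. In particular $V\in L^2$ and $r|V|\to0$ as $r\to0$.

Suppose $\Psi$ were bounded in $\{t+r\le d'\}$. Then Green's formula for $\Psi$ and $V$ has no contribution from $r=0$, and (8.1) gives
$$\int_{t=0}\langle\Psi,V\rangle=O(\varepsilon^{3/2}).$$
On the other hand, in terms of the components of $V$, this integral equals
$$\varepsilon C_1\int_{t=0,\ |\varphi|<\pi/2}f(x^2)\,\overline{(u_0-v_0)}+O(\varepsilon^2).$$
In the sector, $\operatorname{Re}(u_0-v_0)\le0$, with strict inequality for $d<r<d'$. So the coefficient of $\varepsilon$ is nonzero. This is a contradiction for small $\varepsilon>0$. ∎

**Scope.** The results are local in time, and concern closed strings and data that are smooth in the conormal sense of (1.1). Angles larger than $2\pi$ are not treated. For them Lemma 3 acquires further singular exponents, which enter the constraint $\chi$.
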